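\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill$\square$\par}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pa}[1]{\bigskip\noindent{\bf #1}\ \ }
\newcommand{\pf}{\medskip{\bf Proof.}\ }
\begin{document}

\begin{center}
{\LARGE Integrality for random group factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract.} Let $\G$ be an ICC group satisfying a strong form of \.Zuk's spectral criterion, and let $\La$ be a torsion-free hyperbolic group. Every unital embedding of $L(\G)$ into an amplification $L(\La)^t$ is shown to be conjugate to one which takes $C^*_r(\G)$ into matrices over $C^*_r(\La)$. In particular $t$ is an integer. For a Gromov random group at density between $1/3$ and $1/2$ it follows that, with probability tending to one, all finite index subfactors of the group factor have integer index, the one-sided fundamental group is $\N$, and the fundamental group is trivial.
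\end{quote}

\setcounter{section}{-1}
\section{Introduction}

This paper is about the real numbers which occur as dimensions of bimodules over the factor of a Kazhdan group. Three invariants of a II$_1$ factor $M$ record such numbers: the fundamental group $\mathcal F(M)=\{t\mid M\cong M^t\}$, its one-sided version $\mathcal F_s(M)=\{t\mid M\mbox{ embeds unitally in }M^t\}$, and the set $\mathcal I(M)$ of Jones indices of finite index subfactors.

Connes proved that $\mathcal F(L(\G))$ is countable when $\G$ is ICC with property (T) ([6]), and asked for its computation ([7, p.~551]). Popa conjectured that it is trivial ([22]), and de la Harpe asked what $\mathcal I(L(\G))$ can be ([12]). Chifan, Ioana, Osin and Sun conjectured that $\mathcal F_s(L(\G))=\N$ ([4]). This equality implies both $\mathcal F=\{1\}$ and $\mathcal I\subset\N$, but it fails for some Kazhdan groups ([3]). These invariants have been determined for groups constructed as extensions of special kinds ([1],[2],[4],[5]). For Kazhdan lattices in characteristic zero, including the hyperbolic ones of rank one, finite index bimodules are classified in [19]. Those arguments rely on distinguished normal subgroups or on an ambient algebraic group.

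We prove $\mathcal F_s(L(\G))=\N$ for random groups in Gromov's model, with any number $\geq2$ of generators and any density $1/3<d<1/2$ (Theorem 6.3). The reason is a regularity theorem (Theorem 5.2). Suppose that $\G$ is ICC and is generated by the edges of a system of triangles whose links are very good expanders, and that $\La$ is torsion-free hyperbolic. Then an embedding $L(\G)\to L(\La)^t$ can always be conjugated so that $\G$ acts by matrices over $C^*_r(\La)$. Thus $t$ is the trace of a projection over $C^*_r(\La)$, and such traces are known to be integers. Our hypothesis is stronger than property (T), and we do not treat all hyperbolic Kazhdan groups.

The proof has two steps. First we approximate the generators of $\G$ by matrices over $\C\La$ and improve the approximation by averaging along paths in the links. One round multiplies the degree by a constant and divides the error by the sixth power of that constant. This uses the local spectral method of Garland and \.Zuk ([8],[25]), and is in the spirit of local correction on high-dimensional expanders ([14]). The resulting matrices are accurate only on a subspace, which the construction does not describe. In the second step we show that this subspace is itself almost defined over $\C\La$, by means of the rapid decay property and Ozawa's multipliers ([21]).

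There are six sections after this one. Section 1 collects facts about hyperbolic groups. Expanding triangles are defined in section 2. Sections 3 and 4 carry out the two steps. Section 5 contains the regularity and integrality theorems, and section 6 the application to random groups.

\section{Preliminaries}

\subsection{Matrices over $L(\La)$}

Throughout, $\La$ is a hyperbolic group with word length $|\cdot|$, and $M=L(\La)$. We write $\Tr$ for the non-normalized trace on matrices over $M$. A rectangular matrix $y$ over $M$ has a Fourier series $\sum_g\hat y(g)g$ with scalar matrix coefficients, and
\[
\|y\|_2^2=\Tr(y^*y)=\sum_g\|\hat y(g)\|_{HS}^2 .
\]
The parts of the series with $|g|\leq r$ and $|g|>r$ are denoted $y_{\leq r}$ and $y_{>r}$. We say $y$ has {\it degree} $\leq r$ if $y_{>r}=0$. A {\it contraction} is a matrix with operator norm $\|y\|\leq1$.

The notation $y=y'+O(\e)$ always means $\|y-y'\|_2\leq C\e$. Constants $C$ may change from line to line. They may depend on the groups and on the embedding under study, but never on the size of the matrices.

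\subsection{Rapid decay}

By the extension of Haagerup's inequality ([10]) to hyperbolic groups ([11],[13]),
\begin{equation}\label{rd}
\|y\|\leq C(1+r)^2\|y\|_2\qquad\mbox{if $y$ has degree $\leq r$.}
\end{equation}
The matrix case follows from the scalar case, since $\|y\|\leq\|\sum_g\|\hat y(g)\|\,g\|$. Applying this twice, a function $K$ on $\La\times\La$ supported in a product of two balls of radius $r$ acts in the regular representation with norm at most $C(1+r)^4\|K\|_2$.

\subsection{Smooth truncation}

Fix $\varphi\in C_c^\infty(\mathbb R)$ with $0\leq\varphi\leq1$, $\varphi=1$ on $[0,1]$ and $\varphi=0$ on $[2,\infty)$. For $r\geq1$ put
\[
\Phi_r(y)=\sum_g\varphi(|g|/r)\,\hat y(g)g .
\]
This is a contraction for $\|\cdot\|_2$ and commutes with adjoints. Moreover $\Phi_r(y)$ has degree $\leq2r$ and $\|y-\Phi_r(y)\|_2\leq\|y_{>r}\|_2$.

Ozawa proved that for $|z|<1$ the multiplier $z^{|g|}$ has completely bounded norm at most $C|1-z|/(1-|z|)$ ([21, Theorem 1]). Write $\varphi(x)=\int\psi(\theta)e^{-(1+i\theta)x}d\theta$ with $\psi$ a Schwartz function. For $z=e^{-(1+i\theta)/r}$ Ozawa's bound is at most $C(1+|\theta|)$. Integrating gives, uniformly in $r$,
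\begin{equation}\label{cb}
\|\Phi_r(y)\|\leq C\|y\| .
\end{equation}
Comparing $yy'$ with $\Phi_r(y)\Phi_r(y')$, we deduce
\begin{equation}\label{prod}
\|(yy')_{>4r}\|_2\leq C\big(\|y_{>r}\|_2\|y'\|+\|y\|\,\|y'_{>r}\|_2\big).
\end{equation}

If $x$ is a contraction of degree $\leq n$, where $1\leq n\leq r/2$, then
\begin{equation}\label{comm}
\|\Phi_r(xy)-x\Phi_r(y)\|_2\leq C\,\frac nr\,\|y_{>r/2}\|_2 ,
\end{equation}
and likewise for multiplication on the right. Indeed $y_{\leq r/2}$ contributes nothing to the commutator, so it is enough to bound the norm of the commutator on $L^2$ by $Cn/r$. Cut $\La$ into shells $jn\leq|g|<(j+1)n$. Up to a uniform error $Cn/r$ we may replace $\varphi(|g|/r)$ by a function which is constant on shells and has jumps at most $Cn/r$. Multiplication by $x$ is block tridiagonal for the shells, and the bound follows.

\subsection{Two theorems}

If $\La$ is torsion-free, every projection in $M_k(C^*_r(\La))$ has integer trace. This is Puschnigg's theorem ([23]). It also follows from the Baum--Connes conjecture for hyperbolic groups ([17]).

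By Ozawa's solidity theorem ([20]), the relative commutant of a diffuse subalgebra of $M$ is amenable. The same holds in every corner of $M_N(M)$, since this is a corner of $L(\La\times F)$ for a suitable finite group $F$.

\section{Expanding triangles}

\pa{2.1} All random variables will take finitely many values. For a random vector $Z$ in a Hilbert space we put $|Z|=(\E\|Z\|^2)^{1/2}$. Two random variables $a,b$ have {\it correlation at most} $\la$ if
\[
\big|\,\E[f(a)\mid b]-\E f(a)\,\big|\leq\la\,|f(a)|
\]
for all scalar functions $f$. The condition is symmetric in $a$ and $b$. It extends to Hilbert space valued $f$, and it passes to functions of $a$ and of $b$.

\medskip
{\bf Definition.} An {\it expanding triangle} in a group is a random triple $(a,b,c)$ of elements with $abc=e$ such that, for some integer $m\geq1$ and some $0<\la\leq10^{-10}m^{-14}$,
\begin{description}
\item{(i)} any two of $a,b,c$ have correlation at most $\la$;
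\item{(ii)} each value of $a$, of $b$ and of $c$ has probability at least $\la^{2m-2}$.
\end{description}
Let $S$ be the set of products $a'a''^{-1}$, where $a',a''$ are values of $a$. A group is {\it strongly expanding} if it contains an expanding triangle whose set $S$ generates it.

\medskip
The joint laws of the three pairs play the role of links. Note that $S=S^{-1}$, that $e\in S$, and that the rotated triple $(c,a,b)$ is again an expanding triangle.

\pa{2.2 Remark.} For an expanding triangle in any group, the subgroup $\langle S\rangle$ is strongly expanding. Indeed, fix a value $(a_*,b_*,c_*)$ and replace the triple by $(aa_*^{-1},a_*bc_*,c_*^{-1}c)$. This leaves $S$ unchanged, puts all values of $a$ in $\langle S\rangle$, and makes $(e,e,e)$ a value. Since $\la<1$, the bipartite graph of values of $(b,c)$ is connected. The relation $abc=e$ then puts all values of $b$ and $c$ in $\langle S\rangle$.

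\medskip
The next lemma is a form of \.Zuk's criterion ([25]). We include a proof by iterated averaging (compare [16]).

\pa{2.3 Lemma.} {\it A strongly expanding group has property {\rm(T)}. More precisely, in any unitary representation $\pi$, each vector $\xi$ is within $C\max_{s\in S}\|\pi(s)\xi-\xi\|$ of an invariant vector.}

\pf Write the triangle as $(a_0,a_1,a_2)$, with indices mod 3. For vectors $\xi_0,\xi_1,\xi_2$ put $d_i=|\xi_i-\pi(a_i)\xi_{i+1}|$. Let $X=\pi(a_{i+2})\xi_i$ and $X'=\pi(a_{i+1})^{-1}\xi_{i+1}$. By (i),
\[
d_i^2=|X-X'|^2\geq\|\E X-\E X'\|^2+(1-\la)\big(|X-\E X|^2+|X'-\E X'|^2\big).
\]
Replace $\xi_{i+2}$ by $\E X$. This moves it by at most the old value of $d_{i+2}$, and afterwards $d_{i+1}^2+d_{i+2}^2\leq d_i^2/(1-\la)$.

Start with $\xi_0=\xi$ and $\xi_1=\pi(a_*)^{-1}\xi$ for a value $a_*$ of $a_0$, so that $d_0\leq\max_{s\in S}\|\pi(s)\xi-\xi\|$. Define $\xi_2$ by the step with $i=0$. Then repeat the step, each time with an index for which $d_i$ is least. The least $d_i^2$ is multiplied by at most $2/3$, and each new $d_j$ is at most twice the previous minimum. So the triples converge geometrically. In the limit $d_0=0$, which makes $\xi_0$ invariant under $S$. \qed

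\section{Improving approximate intertwiners}

\pa{3.1} From now until the end of 5.1, $\G$ is an ICC strongly expanding group, $p\in M_N(M)$ is a projection with $\Tr p=t>0$, and we are given a unital embedding $L(\G)\to pM_N(M)p$. The image of $\gamma\in\G$ is denoted $u_\gamma$. By uniqueness of the trace, the $u_\gamma$ are orthogonal in $L^2$ and $\|u_\gamma\|_2^2=t$.

A {\it connection} for the triangle $(a,b,c)$ consists of contractions $\alpha\in pM_{N,k}(M)$ and $\beta\in pM_{N,k'}(M)$, together with a contraction $x(a)\in M_{k,k'}(\C\La)$ for each value of $a$. Its {\it size} is $\max(k,k')$ and its {\it degree} is the largest degree of the $x(a)$. No bound is imposed on the degrees of $\alpha$ and $\beta$. We define its errors, bias and energy by
\begin{gather*}
f^+(a)=\alpha x(a)-u_a\beta,\qquad f^-(a)=u_a\beta x(a)^*-\alpha,\\
h=\max\big(\|\E\,u_a^{-1}f^+(a)\|_2,\ \|\E f^-(a)\|_2\big),\\
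\En=\|\alpha\|_2^2+\|\beta\|_2^2-2\re\E\langle\alpha x(a),u_a\beta\rangle .
\end{gather*}
For random matrices, $|\cdot|$ is formed with the norm $\|\cdot\|_2$. As the $x(a)$ are contractions, $|f^\pm|^2\leq\En$.

We shall use three operations. The first reduces the bias, the second uses a small bias to reduce the errors, and the third turns small errors into small energy.

\pa{3.2 Lemma.} {\it Suppose $\En\leq\e^2$. By moving $\alpha$ and $\beta$ at most $\e/\la$ in $\|\cdot\|_2$, and keeping $x$, one obtains a connection with $\En\leq\e^2$ and $h\leq\la\e$.}

\pf On pairs of $L^2$ matrices consider the selfadjoint contraction
\[
\mathcal P(\alpha,\beta)=\big(\E\,u_a\beta x(a)^*,\ \E\,u_a^{-1}\alpha x(a)\big).
\]
It takes pairs of contractions to pairs of contractions. With $v=(\alpha,\beta)$ we have $\En=\langle(1-\mathcal P)v,v\rangle$ and $h\leq\|(1-\mathcal P)v\|_2$. Replace $v$ by $Q^Rv$, where $Q=(1+\mathcal P)/2$ and $R=\lceil\la^{-2}\rceil$. The energy does not increase. For $0\leq q\leq1$ we have $(1-q^R)^2\leq R(1-q)$ and $(1-q)q^{2R}\leq1/(2R)$. By the spectral theorem,
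\[
\|v-Q^Rv\|_2^2\leq R\e^2/2,\qquad\|(1-\mathcal P)Q^Rv\|_2^2\leq\e^2/R .
\]
Both assertions follow. \qed

\pa{3.3 Lemma.} {\it Let $(\alpha,\beta,x)$ be a connection for $(a,b,c)$ of degree $\leq n$, and put
\[
\Theta=h+\la\max(|f^+|,|f^-|).
\]
There is a connection $(\alpha_1,\alpha,y)$ for $(c,a,b)$ of degree $\leq2mn$, with $\|\alpha_1\|_2=\|\alpha\|_2$, whose errors and bias satisfy
\[
|f_1^+|\leq10m\Theta,\qquad h_1\leq10m\Theta,\qquad|f_1^-|\leq2|f^+|+10m\Theta .
\]
The size is multiplied by at most $\la^{-2m}$. For some value of $c$,}
\begin{equation}\label{gram}
\|\alpha_1^*\alpha_1-y(c)\alpha^*\alpha\,y(c)^*\|_2\leq2|f_1^-| .
\end{equation}

\pf Let $c_0,b_1,c_1,\dots,b_m,c_m$ be the Markov chain in which each pair $(b_i,c_{i-1})$ and $(b_i,c_i)$ has the law of $(b,c)$. Let $\rho$ be the density of $(b_1,c_m)$ with respect to the product of its marginals, and $\rho_0$ that of $(c_0,c_m)$. There are $2m-1$ steps from $b_1$ to $c_m$. So (i) and (ii) show that $\rho$ differs from 1 pointwise by at most $\la^{2m-1}/\la^{2m-2}=\la$. The same holds for $\rho_0$, which is an average of values of $\rho$.

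Attach the vector $u_c\alpha$ to a state $c$, and $u_b^{-1}\beta$ to a state $b$. To a step $c\to b$ attach the matrix $x(a)$, and to a step $b\to c$ the matrix $x(a)^*$, where $a=(bc)^{-1}$. The errors made in these steps are
\begin{align*}
u_c\alpha\,x(a)-u_b^{-1}\beta&=u_b^{-1}\,u_a^{-1}f^+(a),\\
u_b^{-1}\beta\,x(a)^*-u_c\alpha&=u_c\,f^-(a).
\end{align*}
Each is a function of $a$ multiplied by a unitary which depends only on the state of arrival. By (i), its conditional expectation given the state of arrival has norm $|\cdot|$ at most $\Theta$.

Let $X$ be the ordered product of the $2m$ matrices along the chain. Telescoping gives
\[
D:=u_{c_0}\alpha X-u_{c_m}\alpha=D_1+\dots+D_{2m},
\]
where $D_i$ is the error of the $i$-th step multiplied on the right by the matrices of the later steps. Condition first on the state reached at step $i$ and on all later states. By the Markov property,
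\begin{equation}\label{mean}
\big|\E[D_i\mid c_m]\big|\leq\Theta .
\end{equation}
Now define
\begin{align*}
K(c,c')&=\E[X\mid c_0=c,\ c_m=c'],\\
F(c,c')&=u_c\alpha K(c,c')-u_{c'}\alpha=\E[D\mid c_0=c,\ c_m=c'].
\end{align*}
Each $K(c,c')$ is a contraction of degree $\leq2mn$, and $K(c,c')^*=K(c',c)$ by reversibility. For functions of two states, $|\cdot|$ will be taken with respect to the product of the marginals.

Split $F=F_1+F'$ according to $D=D_1+D'$. Since $\rho_0\geq1/2$, we have $|F_1|\leq2|f^+|$. The variable $D'$ depends only on $b_1,c_1,\dots,c_m$. Hence, by the Markov property,
\[
\rho_0(c,c')F'(c,c')=\E[J(b,c')\mid c],\qquad
J(b,c')=\rho(b,c')\,\E[D'\mid b_1=b,\ c_m=c'],
\]
where in the first formula $c'$ is fixed and $(b,c)$ has its given joint law. We have $|J|\leq\sqrt2\,|D'|\leq3m\max|f^\pm|$. The mean of $J(b,c')$ over $b$ is $\E[D'\mid c_m=c']$, which has norm at most $2m\Theta$ by (\ref{mean}). Applying (i) for each $c'$ gives $|\rho_0F'|\leq5m\Theta$. Thus
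\[
|F|\leq2|f^+|+10m\Theta .
\]
Let $\mu$ be the law of $c$, and put $\bar F(c')=\sum_c\mu(c)F(c,c')$. Inserting the weight $\rho_0$ in this sum turns it into $\E[D\mid c_m=c']$. Therefore
\[
|\bar F|\leq2m\Theta+\la|F|\leq10m\Theta .
\]

Let $\alpha_1$ be the block row $(\mu(c)^{1/2}u_c\alpha)_c$, and let $y(c')$ be the block column $(\mu(c)^{1/2}K(c,c'))_c$. These are contractions, $\|\alpha_1\|_2=\|\alpha\|_2$, and
\begin{align*}
f_1^+(c')&=\alpha_1y(c')-u_{c'}\alpha=\bar F(c'),\\
f_1^-(c)&=u_c\alpha\,y(c)^*-\alpha_1=\big(\mu(c')^{1/2}F(c,c')\big)_{c'} .
\end{align*}
So $|f_1^+|=|\bar F|$, $h_1\leq|\bar F|$ and $|f_1^-|=|F|$. The bound on the size follows from (ii). For (\ref{gram}), take a value $c$ with $\|f_1^-(c)\|_2\leq|f_1^-|$. \qed

\medskip
The third operation is one step of the Newton--Schulz iteration for the polar decomposition.

\pa{3.4 Lemma.} {\it In a connection with errors $f^\pm$, replace each $x=x(a)$ by $(3x-xx^*x)/2$. The result is a connection with energy at most $\frac32(|f^+|^2+|f^-|^2)$.}

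\pf The new matrices are contractions because $(3q-q^3)/2$ maps $[0,1]$ to itself. Fix $a$, and put $\beta'=u_a\beta$ and $\sigma=\re\langle\alpha x,\beta'\rangle$. From $\alpha x=\beta'+f^+$ and $\beta'x^*=\alpha+f^-$ we get
\[
\langle\alpha xx^*x,\beta'\rangle=\|\alpha+f^-\|_2^2+\langle f^+,\beta'+f^++f^-x\rangle .
\]
Also $\re\langle\alpha,f^-\rangle=\sigma-\|\alpha\|_2^2$ and $\re\langle f^+,\beta'\rangle=\sigma-\|\beta\|_2^2$. Therefore
\[
\|\alpha\|_2^2+\|\beta\|_2^2-3\sigma+\re\langle\alpha xx^*x,\beta'\rangle
=\|f^+\|_2^2+\|f^-\|_2^2+\re\langle f^+,f^-x\rangle .
\]
The expectation of the left side is the new energy. \qed

\pa{3.5 Proposition.} {\it There are an increasing geometric progression $(n_j)$, integers $k_j\leq n_j^C$, contractions $\xi_j\in pM_{N,k_j}(M)$, and contractions $x_{j,s}\in M_{k_j}(\C\La)$ of degree $\leq n_j$ for $s\in S$, such that}
\begin{gather*}
\xi_jx_{j,s}=u_s\xi_j+O(n_j^{-6}),\qquad\xi_jx_{j,s}^*=u_s^*\xi_j+O(n_j^{-6}),\\
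\|\xi_j\|_2^2\geq3t/4,\qquad\|(\xi_j^*\xi_j)_{\leq n_j}\|_2\geq\sqrt t/2 .
\end{gather*}

\pf Put $L=12m^2$. Take a connection of degree $\leq n$ and energy $\leq\e^2$. One {\it round} consists of Lemma 3.2, then Lemma 3.3 twice, then Lemma 3.4.

At the first use of Lemma 3.3 we have $\Theta\leq2\la\e$. Its output has $|f_1^+|,h_1\leq20m\la\e$ and $|f_1^-|\leq3\e$. At the second use, therefore, $\Theta\leq23m\la\e$, and both errors of the output are at most $270m^2\la\e$. At the end of the round the degree is at most $Ln$, and the square root of the energy is at most
\[
500m^2\la\e\leq L^{-6}\e .
\]
Here we used $\la\leq10^{-10}m^{-14}$. Let $\alpha'$ be the first vector of the new connection. Then $\|\alpha'\|_2\geq\|\alpha\|_2-\e/\la$. By (\ref{gram}) there is a contraction $y$ of degree $\leq Ln/2$ with
\[
\|\alpha'^*\alpha'-y\alpha^*\alpha y^*\|_2\leq2\e/\la+8\e\leq3\e/\la .
\]

Start with $\alpha=\beta=p$. Given $\e_0>0$, Kaplansky's theorem provides contractions $x(a)\in M_N(\C\La)$ so close to $u_a$ that the energy is at most $\e_0^2$. Choose $d_0\geq1$ which bounds their degrees and satisfies $\|p_{>d_0}\|_2\leq\e_0$. After $i$ rounds the degree is at most $d_0L^i$, the energy is at most $(L^{-6i}\e_0)^2$, and the size is at most exponential in $i$. Summing the losses gives
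\[
\|\alpha\|_2\geq\sqrt t-2\e_0/\la,\qquad\|(\alpha^*\alpha)_{>2d_0L^i}\|_2\leq5\e_0/\la .
\]
Take $\e_0$ so small that $\|\alpha\|_2^2\geq3t/4$ and the last quantity is at most $\sqrt t/4$. Since $\alpha\alpha^*$ is supported under $p$, we have $\|\alpha^*\alpha\|_2\geq\|\alpha\|_2^2/\sqrt t\geq3\sqrt t/4$.

After $3j$ rounds the triangle is again $(a,b,c)$. Let $\xi_j$ be the vector $\alpha$ at that stage, and put $n_j=2d_0L^{3j}$. For each $s\in S$ choose values with $s=a'a''^{-1}$, and put $x_{j,s}=x(a')x(a'')^*$. By (ii), the errors at each individual value of $a$ are $O(n_j^{-6})$. This gives the two intertwining relations. \qed

\section{Decay of Gram matrices}

\pa{4.1} In this section the embedding is assumed {\it irreducible}: its relative commutant in $pM_N(M)p$ is $\C p$. Then approximate intertwiners are close to multiples of coisometries. Precisely, suppose that $\|A\|\leq C$, $A=pA$, and that for all $s\in S$
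\[
Ax_s=u_sA+O(\e),\qquad Ax_s^*=u_s^*A+O(\e).
\]
Then $u_sAA^*=Ax_sA^*+O(\e)=AA^*u_s+O(\e)$. Lemma 2.3, applied to the action by conjugation, gives
\begin{equation}\label{scalar}
AA^*=t^{-1}\|A\|_2^2\,p+O(\e).
\end{equation}

The next lemma says that left and right multiplication by short words act independently on long words. It is a quantitative relative of the Akemann--Ostrand property used in [20].

\pa{4.2 Lemma.} {\it Let $R$ be a sufficiently large integer, let $U,V$ be random matrices of degree $\leq R$, and let $Z=Z_{>5R}$ be a fixed matrix. Then}
\[
\|\E\,UZV\|_2\leq CR^5\,\|\E\,U\otimes V\|_2\,\|Z\|_2 .
\]

\pf Put $K(g_1,g_2)=\|\E\,\hat U(g_1)\otimes\hat V(g_2)\|_{HS}$ and $\eta(g)=\|\hat Z(g)\|_{HS}$, so that $\|K\|_2=\|\E\,U\otimes V\|_2$. The map $B\mapsto\E\,\hat U(g_1)B\hat V(g_2)$ has Hilbert--Schmidt norm $K(g_1,g_2)$, which bounds its operator norm. It thus suffices to estimate, for $\eta'\geq0$ in $\ell^2(\La)$,
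\[
\Sigma=\sum_{g_1,g,g_2}K(g_1,g_2)\,\eta(g)\,\eta'(g_1gg_2).
\]
Choose a geodesic from $e$ to each element. Put $\eta_i(h_1,h_2)=\eta(h_1h_2)$ if $h_1$ is the vertex at distance $i$ from $e$ on the geodesic to $h_1h_2$, and $\eta_i(h_1,h_2)=0$ otherwise. Define $\eta_i'$ in the same way. Then $\|\eta_i\|_2\leq\|\eta\|_2$ and $\|\eta'_i\|_2\leq\|\eta'\|_2$.

Consider a nonzero term of $\Sigma$, and split $g=h_1h_2$ at distance $2R$. In the quadrilateral with vertices $e,g_1,g_1g,g_1gg_2$, the point $g_1h_1$ is at distance at least $R$ from both short sides. By hyperbolicity, if $R$ is large, it is within a constant $\delta_0$ of a vertex on the geodesic to $g_1gg_2$. Call this vertex $g_1h_1z^{-1}$. Then $|z|\leq\delta_0$, and the vertex is at distance at most $3R+\delta_0$ from $e$. Hence
\[
\Sigma\leq\sum_{i\leq3R+\delta_0}\ \sum_{|z|\leq\delta_0}\ \sum_{g_1,g_2,h_1,h_2}K(g_1,g_2)\,\eta_{2R}(h_1,h_2)\,\eta_i'(g_1h_1z^{-1},zh_2g_2).
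\]
The innermost sum is a coefficient of $K$ in the regular representation of $\La\times\La^{op}$. By 1.2 it is at most $CR^4\|K\|_2\|\eta\|_2\|\eta'\|_2$. \qed

\pa{4.3 Proposition.} {\it Suppose that for each $n$ in an unbounded set we are given $k\leq n^C$, a contraction $\xi\in pM_{N,k}(M)$, and contractions $x_s\in M_k(\C\La)$ of degree $\leq n$, with
\[
\xi x_s=u_s\xi+O(n^{-6}),\qquad\xi x_s^*=u_s^*\xi+O(n^{-6})\qquad(s\in S).
\]
Let $G=\xi^*\xi$, and suppose $\|G_{\leq n}\|_2$ is bounded away from zero. Then for some constant $C_1$,}
\[
\|G_{>C_1n^2}\|_2\leq Cn^{-5}.
\]

\pf We may assume $n$ large. Let $\nu$ be the uniform measure on $S$. The group $\G$ is infinite and has property (T), so it is non-amenable and $\|\nu^{*\ell}\|_2$ decays exponentially in $\ell$. We take $\ell=\lceil C_0\log n\rceil$, with $C_0$ to be chosen.

Let $\omega=(s_1,\dots,s_\ell)$ be a uniformly random word in $S$, and put
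\[
u_\omega=u_{s_1}\cdots u_{s_\ell},\qquad x_\omega=x_{s_1}\cdots x_{s_\ell},\qquad y_\omega=\xi^*u_\omega\xi .
\]
Up to errors $O(\ell n^{-6})$, uniformly in $\omega$, we have $\xi x_\omega=u_\omega\xi$ and $x_\omega\xi^*=\xi^*u_\omega$. Up to such errors, therefore,
\begin{equation}\label{words}
y_\omega=Gx_\omega=x_\omega G,\qquad x_\omega Gx_\omega^*=G .
\end{equation}

Write $\delta(r)=\|G_{>r}\|_2$. Fix an integer $r$ with $n^2\leq r\leq n^3$, and put
\[
Y=\Phi_r(G),\qquad\e=\frac{\ell n}{r}\,\delta(r/2)+\ell n^{-6}.
\]
Then $Y=Y^*$, and $\|Y\|\leq C$ by (\ref{cb}). We shall prove
\begin{equation}\label{rec}
\delta(52r)\leq C\e .
\end{equation}
By (\ref{comm}) and (\ref{words}),
\begin{equation}\label{Y}
\Phi_r(y_\omega)=Yx_\omega+O(\e)=x_\omega Y+O(\e).
\end{equation}
The same holds for words of length one.

We first show that $YG$ is close to a matrix of low degree. Consider the map
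\[
\mathcal T(Z)=\E\,\Phi_r(y_\omega)\,Z\,x_\omega^* .
\]
By (\ref{words}) and (\ref{Y}), $\mathcal T(G)=YG+O(\e)$. The map $B\mapsto\Phi_r(\xi^*B\xi)$ is a contraction of $L^2$, the $u_\gamma$ are orthogonal, and $\|x_\omega\|_2\leq\sqrt k$. Consequently
\[
\|\E\,\Phi_r(y_\omega)\otimes x_\omega^*\|_2\leq\|\E\,u_\omega\otimes x_\omega^*\|_2\leq\sqrt{tk}\,\|\nu^{*\ell}\|_2 .
\]
Apply Lemma 4.2 with $R=2r$. Both $r$ and $k$ are bounded by fixed powers of $n$, so we can choose $C_0$ such that $\mathcal T(G_{>10r})=O(n^{-6})$. On the other hand $\mathcal T(G_{\leq10r})$ has degree $\leq13r$. Thus
\begin{equation}\label{YG}
\|(YG)_{>13r}\|_2\leq C\e .
\end{equation}

Next we recover $G$ from $YG$. By (\ref{Y}) for words of length one, and its adjoint, $A=\xi Y$ satisfies the hypotheses of 4.1. Hence $AA^*=\kappa p+O(\e)$ with $\kappa=\|A\|_2^2/t$. The number $\kappa$ is bounded away from zero, because
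\[
\sqrt t\,\|A\|_2\geq\Tr(\xi Y\xi^*)=\langle\Phi_r(G),G\rangle\geq\|G_{\leq n}\|_2^2 .
\]
Now
\[
(YG)^*(YG)=\xi^*AA^*\xi=\kappa G+O(\e).
\]
Together with (\ref{prod}) and (\ref{YG}), this proves (\ref{rec}).

Put $\delta_i=\delta(104^in^2)$. Taking $r=2\cdot104^in^2$ in (\ref{rec}) gives
\[
\delta_{i+1}\leq C\,\frac{\log n}{n}\,\delta_i+Cn^{-6}\log n\qquad(0\leq i\leq5).
\]
Since $\delta(n^2)\leq\sqrt t$, we obtain $\delta_6\leq C(\log n)^6n^{-6}\leq Cn^{-5}$. \qed

\section{Regularity and integrality}

\pa{5.1 Theorem.} {\it Let $\G$ be an ICC strongly expanding group, let $\La$ be a hyperbolic group, and let $L(\G)\to pM_N(L(\La))p$ be an irreducible unital embedding. Then there are $k$ and a partial isometry $w\in M_{N,k}(L(\La))$ with $ww^*=p$ such that}
\[
w^*u_\gamma w\in M_k(C^*_r(\La))\qquad\mbox{\it for all }\gamma\in\G .
\]

\pf Take $\xi_j$ from Proposition 3.5, and put $v_j=\sqrt t\,\xi_j/\|\xi_j\|_2$. Then $\|v_j\|\leq2$, and (\ref{scalar}) gives $v_jv_j^*=p+O(n_j^{-6})$.

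Apply Proposition 4.3 to the row $2^{-1/2}(\xi_j,\xi_{j+1})$ and the matrices $x_{j,s}\oplus x_{j+1,s}$, with $n=n_{j+1}$. It shows that $v_j^*v_j$ and $v_{j+1}^*v_j$ are within $O(n_j^{-5})$ of matrices of degree $\leq r_j:=C_1n_{j+1}^2$. Since $v_j^*u_sv_j=v_j^*v_jx_{j,s}+O(n_j^{-6})$, the matrix $v_j^*u_sv_j$ is within $O(n_j^{-5})$ of a matrix of degree $\leq Cn_j^2$.

We now patch the $v_j$ together. Put $T_j=\Phi_{r_j}(v_{j+1}^*v_j)$. Then $\|T_j\|\leq C$ and
\[
v_{j+1}T_j=v_j+O(n_j^{-5}),\qquad T_j^*T_j=v_j^*v_j+O(n_j^{-5}).
\]
So $(T_j^*T_j)^2-T_j^*T_j$ is $O(n_j^{-5})$ and has degree $\leq Cn_j^2$. By (\ref{rd}) its operator norm is at most $C/n_j$. It follows that $\|T_j\|\leq1+C/n_j$.

Fix a large index $i$. The constants below do not depend on $i$. For $j\geq i$ let $B_j=T_{j-1}\cdots T_i$, with $B_i=1$. Since $(n_j)$ is geometric, $\|B_j\|\leq C$ and $B_j$ has degree $\leq Cn_j^2$. The sequence $v_jB_j$ converges in $L^2$ to some $\zeta\in pM_{N,k_i}(M)$, and
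\[
\|\zeta\|\leq C,\qquad\zeta=v_jB_j+O(n_j^{-5}),\qquad\zeta\zeta^*=p+O(n_i^{-5}).
\]
For $s\in S$ put $G_s=\zeta^*u_s\zeta$. For every $j\geq i$, this is within $O(n_j^{-5})$ of a matrix of degree $\leq Cn_j^2$. Hence
\begin{equation}\label{tail}
\|(G_s)_{>r}\|_2\leq Cr^{-5/2}\qquad(r\geq Cn_i^2).
\end{equation}
By (\ref{rd}), the dyadic blocks of the Fourier series of $G_s$ are summable in operator norm. So $G_s\in M_{k_i}(C^*_r(\La))$.

It remains to replace $\zeta$ by a partial isometry. The matrix
\[
G_s^*G_s-G_e=\zeta^*u_s^*(\zeta\zeta^*-p)u_s\zeta
\]
is $O(n_i^{-5})$, and by (\ref{prod}) it satisfies an estimate of the form (\ref{tail}). Summing (\ref{rd}) over dyadic blocks, we get
\begin{equation}\label{norm}
\|\zeta^*u_s^*(\zeta\zeta^*-p)u_s\zeta\|\leq C/n_i .
\end{equation}
For $s=e$ this says that the spectrum of $G_e$ is within $C/n_i$ of $\{0,1\}$. Let $\chi$ be a continuous function with $\chi(q)=0$ near 0 and $\chi(q)=q^{-1/2}$ near 1. For large $i$, $w=\zeta\chi(G_e)$ is a partial isometry with $w^*u_sw\in M_{k_i}(C^*_r(\La))$ for $s\in S$. Moreover $\|w-\zeta\|\to0$ as $i\to\infty$.

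Let $P=p-ww^*$. As $i\to\infty$ we have $\Tr P\to0$, and $\|Pu_sw\|\to0$ by (\ref{norm}). Also
\[
\|u_sPu_s^*-P\|_2^2=2\|Pu_sw\|_2^2\leq2\|Pu_sw\|^2\Tr P .
\]
Lemma 2.3 and irreducibility now give
\[
(1-t^{-1}\Tr P)\Tr P=\|P-t^{-1}(\Tr P)p\|_2^2\leq o(1)\Tr P .
\]
Thus $P=0$ for large $i$. Then $\gamma\mapsto w^*u_\gamma w$ is multiplicative, and the assertion passes from $S$ to $\G$. \qed

\pa{5.2 Theorem.} {\it Let $\G$ be an ICC strongly expanding group and let $\La$ be a torsion-free hyperbolic group. Then the conclusion of Theorem $5.1$ holds for every unital embedding $L(\G)\to pM_N(L(\La))p$, and $\Tr p$ is an integer.}

\pf If the embedding is irreducible, $\Tr p=\Tr(w^*w)$ is an integer by 5.1 and 1.4.

In general the relative commutant is atomic. Indeed, if its diffuse part had unit $z\neq0$, solidity would make $L(\G)z\cong L(\G)$ amenable. So $p=\sum z_i$, with $z_i$ minimal projections of the relative commutant. Cutting by $z_i$ gives an irreducible embedding. Each $\Tr z_i$ is therefore a positive integer, and the sum is finite. Take for $w$ the block row of the partial isometries which 5.1 provides for the $z_i$. \qed

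\pa{5.3 Corollary.} {\it Let $\La$ be a torsion-free hyperbolic group which has a nontrivial strongly expanding subgroup. If $L(\La)$ embeds unitally in $L(\La')^t$ for a torsion-free hyperbolic group $\La'$, then $t\in\N$. In particular}
\[
\mathcal F_s(L(\La))=\N,\qquad\mathcal F(L(\La))=\{1\},\qquad\mathcal I(L(\La))\subset\N .
\]

\pf The subgroup $\G$ is infinite and has property (T), so it is not virtually cyclic. Centralizers of nontrivial elements of $\La$ are cyclic. Hence both $\G$ and $\La$ are ICC. The first assertion follows by restricting the embedding to $L(\G)$ and applying 5.2.

Put $M=L(\La)$. Diagonal embeddings show that $\N\subset\mathcal F_s(M)$, so equality holds. If $t\in\mathcal F(M)$, then $t$ and $1/t$ are both integers. Finally, consider a subfactor of $M$ of finite index $t$, with basic construction $M_1$. The right $M$-module $L^2(M_1)$ has dimension $t$. The left action of $M$ on it is a unital embedding $M\to M^t$, so $t\in\N$. \qed

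\section{Random groups}

\pa{6.1} Fix an integer $q\geq2$ and a density $0<d<1$. In Gromov's model, $\La$ has $q$ generators and $\lfloor(2q-1)^{dl}\rfloor$ relators, chosen independently and uniformly among the reduced words of length $l$. One may equally use cyclically reduced words. A property holds {\it asymptotically almost surely} (a.a.s.) if its probability tends to one as $l\to\infty$. For $d<1/2$ the group is a.a.s.\ infinite, torsion-free and hyperbolic ([9],[18]).

As in the proof of property (T) for these groups ([15],[25]), we obtain triangles by cutting suitable relators into three parts.

\pa{6.2 Proposition.} {\it If $d>1/3$, then a.a.s.\ the subgroup of $\La$ represented by words of even length is strongly expanding.}

\pf Write $l=l_0+l_1+l_2$ with $|l_i-l/3|<1$, and fix a generator $\mathsf x$. Let $W_i$ be the set of reduced words of length $l_i$ which begin and end with $\mathsf x$. Put $N_i=\#W_i$ and $N=\max N_i$. Each $N_i$ is comparable to $(2q-1)^{l/3}$.

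Concatenation maps $W_0\times W_1\times W_2$ injectively to cyclically reduced words of length $l$. The proportion of all reduced words obtained in this way is bounded below. So for some $\sigma=\sigma(d)>0$, the number $R$ of relators of this form is a.a.s.\ at least $N^{1+3\sigma}$. Given $R$, they are independent and uniform in $W_0\times W_1\times W_2$. Let $\pi$ be their empirical distribution, with marginals $\pi_i$ and $\pi_{ij}$.

For $i\neq j$, the matrix $\sqrt{N_iN_j}\,\pi_{ij}$ is the average of $R$ independent copies of a matrix $X$ which has a single nonzero entry $\sqrt{N_iN_j}$, in a uniformly random position. The matrix $\E X$ has rank one and norm one, while $\|X\|$, $\|\E XX^*\|$ and $\|\E X^*X\|$ are at most $N$. For $0<\e\leq1$, the matrix Bernstein inequality ([24, Theorem 1.6]) bounds the probability that the average is further than $\e$ from $\E X$ in norm by $2N\exp(-R\e^2/(CN))$. So a.a.s.\ this distance is $o(N^{-\sigma})$. By Chernoff's bound, a.a.s.\ $N_i\pi_i=1+o(N^{-\sigma})$ uniformly on $W_i$.

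Under $\pi$, the correlation of the $i$-th and $j$-th words is the second singular value of the matrix
\[
\big(\pi_i(v)^{-1/2}\,\pi_{ij}(v,v')\,\pi_j(v')^{-1/2}\big)_{v,v'} .
\]
This matrix is within $o(N^{-\sigma})$ of a matrix of rank one. So the correlation is a.a.s.\ at most $\la=N^{-\sigma}$.

Let $(a,b,c)$ be the image in $\La$ of a triple with law $\pi$. Then $abc=e$, condition (i) holds, and each value has probability at least $1/(2N)$. Fix $m$ with $\sigma(2m-2)\geq2$. Then (ii) holds, and $\la\leq10^{-10}m^{-14}$ for large $l$. By 2.2, $\langle S\rangle$ is strongly expanding.

Every word of $W_0$ has positive probability. Let $\mathsf y$ be a letter (a generator or its inverse) other than $\mathsf x^{\pm1}$. Compare $\mathsf{xy}\mathsf x^{l_0-2}$ with $\mathsf x^{l_0}$, and $\mathsf{xy}\mathsf x^{-1}\mathsf y\mathsf x^{l_0-4}$ with $\mathsf{xyxy}\mathsf x^{l_0-4}$. We find that $\mathsf x^{-1}\langle S\rangle\mathsf x$ contains $\mathsf y\mathsf x^{-1}$ and $\mathsf y\mathsf x^{-2}\mathsf y^{-1}$, hence also $\mathsf x^{-2}$. These elements generate the subgroup represented by even words. That subgroup is normal and contains $S$, so it equals $\langle S\rangle$. \qed

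\pa{6.3} The subgroup in 6.2 has index at most two, so it is nontrivial when $\La$ is infinite. For odd $l$ it is all of $\La$. Thus 5.2, 5.3, 6.1 and 6.2 give the following.

\medskip
{\bf Theorem.} {\it Let $q\geq2$ and $1/3<d<1/2$, and let $\La$ be a random group on $q$ generators at density $d$. Then a.a.s.\ $L(\La)$ is a {\rm II}$_1$ factor with
\[
\mathcal F_s(L(\La))=\N,\qquad\mathcal F(L(\La))=\{1\},\qquad\mathcal I(L(\La))\subset\N .
\]
Moreover, a.a.s.\ the following holds for all torsion-free hyperbolic groups $\La'$ at once. If $L(\La)$ embeds unitally in $L(\La')^t$, then $t$ is an integer, and after conjugation by a partial isometry the embedding takes all words of even length to matrices over $C^*_r(\La')$.}

\newpage
\begin{center}{\bf References}\end{center}
\begin{description}
\item{[1]} J.F.Ariza Mejia, D.N.Amaraweera, I.Chifan and K.Khan, Relative solidity results and their applications to computations of some II$_1$ factor invariants. arXiv:2509.19481.

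\item{[2]} I.Chifan, S.Das, C.Houdayer and K.Khan, Examples of property (T) II$_1$ factors with trivial fundamental group. arXiv:2003.08857.

\item{[3]} I.Chifan, D.Drimbe and A.Ioana, Property (T) groups with arbitrarily long direct product decompositions. arXiv:2612.06551.

\item{[4]} I.Chifan, A.Ioana, D.Osin and B.Sun, Wreath-like products of groups and their von Neumann algebras III: Embeddings. arXiv:2402.19461.

\item{[5]} I.Chifan and J.Lim, Property (T) group factors whose Jones index set equals all positive integers. arXiv:2511.04822.

\item{[6]} A.Connes, A factor of type II$_1$ with countable fundamental group. {\it J. Operator Theory} {\bf 4} (1980), 151--153.

\item{[7]} A.Connes, {\it Noncommutative Geometry}. (Academic Press, 1994).

\item{[8]} H.Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. {\it Ann. of Math.} {\bf 97} (1973), 375--423.

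\item{[9]} M.Gromov, {\it Asymptotic Invariants of Infinite Groups}, London Math. Soc. Lecture Note Ser. {\bf 182}. (Cambridge, 1993).

\item{[10]} U.Haagerup, An example of a non nuclear $C^*$-algebra which has the metric approximation property. {\it Invent. Math.} {\bf 50} (1979), 279--293.

\item{[11]} P.de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint. {\it C. R. Acad. Sci. Paris} {\bf 307} (1988), 771--774.

\item{[12]} P.de la Harpe, Operator algebras, free groups and other groups. {\it Ast\'erisque} {\bf 232} (1995), 121--153.

\item{[13]} P.Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups. {\it Trans. Amer. Math. Soc.} {\bf 317} (1990), 167--196.

\item{[14]} T.Kaufman, D.Kazhdan and A.Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders. {\it Geom. Funct. Anal.} {\bf 26} (2016), 250--287.

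\item{[15]} M.Kotowski and M.Kotowski, Random groups and property (T): \.Zuk's theorem revisited. {\it J. London Math. Soc.} {\bf 88} (2013), 396--416.

\item{[16]} T.de Laat and M.de la Salle, Banach space actions and $L^2$-spectral gap. arXiv:1705.03296.

\item{[17]} I.Mineyev and G.Yu, The Baum--Connes conjecture for hyperbolic groups. {\it Invent. Math.} {\bf 149} (2002), 97--122.

\item{[18]} Y.Ollivier, {\it A January 2005 Invitation to Random Groups}, Ensaios Matem\'aticos {\bf 10}. (Rio de Janeiro, 2005).

\item{[19]} OpenAI, Arithmeticity of twisted finite correspondences for lattices over local fields; The arithmetic category and stable recovery of lattice factors. Preprints (2026), github.com/openai/math.

\item{[20]} N.Ozawa, Solid von Neumann algebras. {\it Acta Math.} {\bf 192} (2004), 111--117.

\item{[21]} N.Ozawa, Weak amenability of hyperbolic groups. {\it Groups Geom. Dyn.} {\bf 2} (2008), 271--280.

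\item{[22]} S.Popa, Some open problems in $W^*$-rigidity. Problem list (2013).

\item{[23]} M.Puschnigg, The Kadison--Kaplansky conjecture for word-hyperbolic groups. {\it Invent. Math.} {\bf 149} (2002), 153--194.

\item{[24]} J.A.Tropp, User-friendly tail bounds for sums of random matrices. {\it Found. Comput. Math.} {\bf 12} (2012), 389--434.

\item{[25]} A.\.Zuk, Property (T) and Kazhdan constants for discrete groups. {\it Geom. Funct. Anal.} {\bf 13} (2003), 643--670.
\end{description}
\end{document}
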